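\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Entropy numbers determine the complexity of first order methods\\ for conic convex programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
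\maketitle

\begin{abstract}
We determine how many products with the constraint operator $G$ and its adjoint are needed to solve a cone constrained convex problem. Variables and residuals may be measured in any pair of UMD norms, for example $L_p$ or Schatten norms with $1<p<\infty$. We give a deterministic Lagrangian method whose duality gap after $4k$ products of each kind is $\Oh(e_k(G)/k)$, where $e_k(G)$ is the $k$-th entropy number of $G$. The bound contains no dimension and no logarithm. It is optimal among deterministic methods in every pair of infinite dimensional UMD spaces and for every regular decay of the entropy numbers. A penalty version needs no Lagrange multipliers and costs an extra factor $\log\log(1/\epsilon)$. The recent $\tilde\Oh(\epsilon^{-2/3})$ bounds for matrix games follow as special cases. For constraint operators that gain $s$ derivatives on a $d$-dimensional domain, the complexity of the Lagrangian method is $\Oh(\epsilon^{-d/(d+s)})$.
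\end{abstract}

\noindent\textbf{Keywords:} conic convex problems, Lagrangian methods, penalty methods, entropy numbers, UMD spaces, oracle complexity.

\noindent\textbf{AMS classification:} 90C25; 90C60; 68Q25; 47B06.

\section{Introduction}
In many large conic problems the constraint operator $G$ can only be applied, and one application may require solving a differential equation. The number of products with $G$ and $G^*$ is then the main cost of a method. Necoara, Patrascu and Glineur \cite{NPG} analyzed the overall cost of Lagrangian and penalty methods in Euclidean norms, with inner iterations included. They obtained $\Oh(1/\epsilon)$ when an optimal Lagrange multiplier exists and $\Oh(\epsilon^{-3/2})$ when it may not. The order $\norm{G}/\epsilon$ is also that of smoothing \cite{Nes05} and of mirror-prox \cite{Nem04}. It is optimal in Euclidean norms if nothing but $\norm{G}$ is known \cite{Nem92,OuyXu}.

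Faster rates are known in two situations. In Euclidean norms, conjugate gradients profit from decaying singular values \cite{AxeLin}. For games between a simplex and either a simplex or a Euclidean ball, Karmarkar, O'Carroll and Sidford \cite{KOS25,KOS26} recently reduced the number of products to $\tilde\Oh(\epsilon^{-2/3})$. This exponent is optimal \cite{KorSha,WuFan}.

\medskip
\noindent\textbf{Motivation}. These results leave three questions.

\noindent(a) Which property of $G$ decides the complexity? The norm does not explain the exponent $2/3$, and singular values are specific to Euclidean norms.

\noindent(b) Is there one method that attains the right complexity for general cones, feasible sets and norms? The analysis in \cite{KOS26} relies on the local norms of the entropy function on the simplex.

\noindent(c) Does the gain persist when no Lagrange multiplier exists?

\medskip
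\noindent\textbf{Contributions}. The answer to (a) is the sequence of entropy numbers $e_k(G)$, and the answers to (b) and (c) are positive. Let $G:E\to F$, and let the simple feasible set lie in a ball of radius $R$. The norms enter only through a constant $\beta$, which equals $1$ in Hilbert spaces and is finite in all UMD spaces.

\noindent$(i)$ We give a method whose duality gap after $4k$ products with $G$ and with $G^*$ is at most
\begin{equation}\label{main}
C\,\beta(E)\,\beta(F^*)\,R\,\frac{e_k(G)}{k}
\end{equation}
(Theorem \ref{th:main}). Its adaptive version needs no information on $G$ (Corollary \ref{cor:adapt}).

\noindent$(ii)$ We solve conic problems without multipliers by $\Oh(\log\log(1/\epsilon))$ calls of this method (Theorem \ref{th:penalty}).

\noindent$(iii)$ We prove that \eqref{main} is optimal for deterministic methods, both in the entropy numbers and in the two constants $\beta$ (Theorems \ref{th:low1} and \ref{th:low2}).

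Only products are counted. For general norms the steps of the method are defined by a potential function that we do not know how to evaluate efficiently. For Euclidean norms and for all symmetric norms on $\R^n$, including $\ell_1$ and $\ell_\infty$, they can be replaced by explicit proximal steps (Theorem \ref{th:explicit}).

\medskip
\noindent\textbf{Notations}. We write $B_E$ for the closed unit ball of $E$ and $|\cdot|$ for the Euclidean norm. The variables $\gamma_1,\gamma_2,\dots$ are independent standard Gaussians. The letters $C,c$ denote positive absolute constants, and $\tilde\Oh$ hides logarithmic factors. All martingales have finite length and take finitely many values.

\section{Problem formulation}
We consider the problem
\begin{equation}\label{problem}
f^*=\min_{u\in U} f(u)\quad\text{s.t.}\quad Gu+g\in\K .
\end{equation}

\begin{assumption}\label{as:basic}
$E$ and $F$ are real reflexive Banach spaces, $G:E\to F$ is bounded and linear, and $g\in F$. The set $U\subseteq RB_E$ is closed and convex, and $\K\subseteq F$ is a closed convex cone. The function $f:U\to\R$ is convex, lower semicontinuous and bounded. Problem \eqref{problem} is feasible.
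\end{assumption}

A method knows all the data except $G$. A \emph{query} at $(u,x)\in E\times F^*$ returns $(Gu,G^*x)$. We use the accuracy criterion that \cite{NPG} uses in the absence of multipliers.

\begin{definition}
A point $u\in U$ is an \emph{$\epsilon$-optimal solution} if $f(u)-f^*\le\epsilon$ and $\dist_\K(Gu+g)\le\epsilon$, where the distance is measured in $F$.
\end{definition}

The core task is a saddle point problem. For a nonempty closed convex set $X\subseteq B_{F^*}$, put $Z=U\times X$ and
\begin{equation}\label{saddle}
\Lag(u,x)=f(u)+\ip{x}{Gu+g},\qquad
\gap(u,x)=\sup_{(u',x')\in Z}\big[\Lag(u,x')-\Lag(u',x)\big]\ge0 .
\end{equation}
For problem \eqref{problem} we take $X=\K^*\cap B_{F^*}$, where $\K^*$ is the polar cone. Then $\max_{x\in X}\ip{x}{v}=\dist_\K(v)$. Other choices of $X$ give matrix games.

\begin{definition}
The \emph{entropy number} $e_k(G)$ is the infimum of all $\rho>0$ such that $G(B_E)$ can be covered by $2^k$ balls of radius $\rho$ in $F$.
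\end{definition}

Thus $e_k(G)\le\norm{G}$, and $e_k(G)\to0$ exactly when $G$ is compact. For a finite path $\bu=(u_0,\dots,u_N)$ in a normed space, define
\[
\Sq(\bu)=\Big(\Ex\Big\|\sum_{j=1}^N\gamma_j(u_j-u_{j-1})\Big\|^2\Big)^{1/2}.
\]
This is a convex function of the path. By Jensen's inequality, omitting terms from the sum cannot increase it.

\begin{definition}
$\beta(E)$ is the supremum of $\Ex\,\Sq(0,Y_1,\dots,Y_N)$ over all martingales $Y_1,\dots,Y_N$ with values in $B_E$.
\end{definition}

\begin{assumption}\label{as:beta}
$\beta(E)<\infty$ and $\beta(F^*)<\infty$.
\end{assumption}

A Hilbert space has $\beta=1$. Hence $\beta(E)$ is at most the Banach--Mazur distance from $E$ to a Hilbert space. Assumption \ref{as:beta} holds if $E$ and $F$ are UMD spaces, that is, spaces in which martingale differences are unconditional. Indeed, this property passes to the dual and bounds the sums above with random signs in place of $\gamma_j$. It also implies finite cotype, so Gaussian and random sign sums are comparable \cite{HNVW}. Examples are $L_p$ spaces, Sobolev spaces and Schatten classes with $1<p<\infty$.

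\subsection{A framework for stable steps}
We need a substitute for the proximal step that keeps $\Sq$ bounded along the iterates. Put $\kappa_U=2R\beta(E)$ and $\kappa_X=2\beta(F^*)$. For a path $\bz=(\bu,\bx)$ in $Z$, let
\[
\sigma(\bz)=\Sq(\bu)/\kappa_U+\Sq(\bx)/\kappa_X .
\]
A \emph{state} is a pair $(\Phi,\bz)$, where $\Phi:Z\to\R$ and $\bz$ is a path in $Z$. We call it \emph{safe} if
\begin{equation}\label{safe}
\Ex\big[\Phi(Y_N)+\sigma(\bz,Y_1,\dots,Y_N)\big]\le2
\end{equation}
for every martingale $Y_1,\dots,Y_N$ with values in $Z$. Potentials defined by a supremum over martingales are the basis of Burkholder's method, which was brought to online learning in \cite{FRS}.

\begin{lemma}\label{lem:safe}
For every $z_0\in Z$ the state $(0,(z_0))$ is safe. Moreover, let $(\Phi,\bz)$ be safe, and let $z$ be the last point of $\bz$.

\noindent$(i)$ We have $\Phi(z')\le2-\sigma(\bz)$ for all $z'\in Z$.

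\noindent$(ii)$ Let $\phi:Z\times Z\to\R$ be convex and lower semicontinuous in its first argument, concave in its second, and zero on the diagonal. Then $(\Phi+\phi(z^+,\cdot),(\bz,z^+))$ is safe for some $z^+\in Z$.

\noindent$(iii)$ If $(\Phi+\chi,(\bz,z^+))$ is safe and $\theta\in[0,1]$, then $(\Phi+\theta\chi,(\bz,z+\theta(z^+-z)))$ is safe.
\end{lemma}

\begin{proof}
The first claim follows from the definition of $\beta$, because $U-u_0\subseteq2RB_E$ and $X-x_0\subseteq2B_{F^*}$. For $(i)$, use the constant martingale $z'$. For $(iii)$, note that $(\Phi,(\bz,z))$ is safe and that the left side of \eqref{safe} is convex in the state.

For $(ii)$, let
\[
P_Y(z^+)=\Ex\big[\Phi(Y_N)+\phi(z^+,Y_N)+\sigma(\bz,z^+,Y_1,\dots,Y_N)\big].
\]
This function is convex and weakly lower semicontinuous on the weakly compact set $Z$. A convex combination of such functions has the same form. To see this, extend the martingales to equal length by repeating their last values, and select one of them at random at time $1$. By the minimax theorem \cite{Fan}, it therefore suffices to find, for each $Y$, a point $z^+$ with $P_Y(z^+)\le2$.

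Take $z^+=\Ex Y_1$. Jensen's inequality gives $\Ex\phi(z^+,Y_N)\le\phi(z^+,z^+)=0$. Since $z^+,Y_1,\dots,Y_N$ is a martingale, \eqref{safe} bounds the remaining terms by $2$.
\end{proof}

\section{First order Lagrangian methods}
The method keeps a low rank model of $G$. Each iteration either makes a full step or finds a pair of directions on which the model is inaccurate. Every such pair multiplies a determinant by a fixed factor, and the entropy numbers bound that determinant.

\subsection{Preliminaries}
Fix $\eta>0$. For a list of pairs $(p_1,q_1),\dots,(p_i,q_i)$ in $E\times F^*$, define $D:\R^i\to E$ and $B:F\to\R^i$ by $D\xi=\sum_j\xi_jp_j$ and $Bv=(\ip{q_j}{v})_j$. Put
\begin{equation}\label{model}
\Gamma=BGD,\qquad
\widehat G_i=GD\,(\eta^2I+\Gamma^T\Gamma)^{-1}\Gamma^T\,BG,\qquad
\Pi_i=\det(I+\eta^{-2}\Gamma^T\Gamma),
\end{equation}
with $\widehat G_0=0$ and $\Pi_0=1$. The \emph{model} $\widehat G_i$ can be computed from the vectors $Gp_j$ and $G^*q_j$.

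\begin{lemma}\label{lem:model}
If a pair $(p,q)$ is appended to the list, then
\[
\Pi_{i+1}\ge\Pi_i\big(1+\eta^{-2}\ip{q}{(G-\widehat G_i)p}^2\big).
\]
\end{lemma}

\begin{proof}
Let $P=(\eta^2I+\Gamma\Gamma^T)^{-1}$ and $Q=(\eta^2I+\Gamma^T\Gamma)^{-1}$. Then
\[
A=\begin{pmatrix}\eta I&\Gamma\\-\Gamma^T&\eta I\end{pmatrix}
\quad\text{satisfies}\quad
\det A=\eta^{2i}\Pi_i,\qquad
A^{-1}=\begin{pmatrix}\eta P&-\Gamma Q\\Q\Gamma^T&\eta Q\end{pmatrix}.
\]
Put $\xi=BGp$, $\zeta=(\ip{q}{Gp_j})_j$ and $\omega=\ip{q}{Gp}$. After the same permutation of rows and columns, the matrix $A$ of the longer list becomes
\[
\begin{pmatrix}A&W\\-W^T&W_0\end{pmatrix},\qquad
W=\begin{pmatrix}0&\xi\\-\zeta&0\end{pmatrix},\qquad
W_0=\begin{pmatrix}\eta&\omega\\-\omega&\eta\end{pmatrix}.
\]
The Schur complement of $A$ is
\[
W_0+W^TA^{-1}W=\begin{pmatrix}\eta(1+\zeta^TQ\zeta)&\delta\\-\delta&\eta(1+\xi^TP\xi)\end{pmatrix},
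\qquad\delta=\omega-\zeta^TQ\Gamma^T\xi=\ip{q}{(G-\widehat G_i)p}.
\]
Its determinant is at least $\eta^2+\delta^2$.
\end{proof}

We use Sudakov's inequality \cite[Section 3.3]{LedTal} in the following form. There is an absolute constant $c_S$ such that every set $T\subseteq\R^k$ with $\Ex\sup_{v\in T}\ip{\gamma}{v}\le w$ is covered by $2^k$ Euclidean balls of radius $c_Sw/\sqrt k$.

\begin{lemma}\label{lem:entropy}
For a list of $k$ pairs, let $S_p^2=\Ex\norm{\sum_j\gamma_jp_j}^2$ and $S_q^2=\Ex\norm{\sum_j\gamma_jq_j}^2$. If $\eta\ge2c_SS_pS_q\,e_k(G)/k$, then $\Pi_k\le78^k$.
\end{lemma}

\begin{proof}
Let $\rho>e_k(G)$ and $\gamma=(\gamma_1,\dots,\gamma_k)$. With probability at least $3/4$ we have $\norm{D\gamma}\le2S_p$. On this event $GD\gamma$ lies in one of $2^k$ fixed balls of radius $2S_p\rho$ in $F$. Moreover,
\[
\Ex\sup_{v\in B_F}\ip{\gamma}{Bv}=\Ex\Big\|\sum_j\gamma_jq_j\Big\|\le S_q .
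\]
By Sudakov's inequality, $B$ maps each of these balls into $2^k$ Euclidean balls of radius $\varrho=2c_SS_pS_q\rho/\sqrt k$. Hence some $v_0\in\R^k$ satisfies
\[
\tfrac34\,4^{-k}\le\mathbb P\big(|\Gamma\gamma-v_0|\le\varrho\big)
\le e^{\varrho^2/(2\eta^2)}\,\Ex\,e^{-|\Gamma\gamma-v_0|^2/(2\eta^2)}
\le e^{\varrho^2/(2\eta^2)}\,\Pi_k^{-1/2}.
\]
For the last inequality, use the singular value decomposition of $\Gamma$. A singular value $s$ contributes a factor of at most $(1+s^2/\eta^2)^{-1/2}$ to the Gaussian integral. As $\rho\downarrow e_k(G)$, the limit of $\varrho^2/\eta^2$ is at most $k$. Therefore $\Pi_k\le\frac{16}{9}(16e)^k\le78^k$.
\end{proof}

\subsection{Low rank Lagrangian method}
The following method solves the saddle point problem \eqref{saddle}.

\begin{center}
\fbox{\parbox{0.94\textwidth}{
\textbf{Algorithm LRL$(k,\nu)$}

Set $\lambda=2k\nu$ and $\eta=\nu/18$. Start from a state $(\Phi,\bz)=(0,(z_0))$ and an empty list of pairs. For $t=1,\dots,2k$ do:
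\begin{enumerate}
\item Query the last point $z=(u,x)$ of $\bz$. Let $\widehat G$ be the model of the list and $H=G-\widehat G$. Define
\begin{align*}
\Lag_t(u',x')&=\Lag(u',x')-\ip{x'-x}{H(u'-u)},\\
\phi_t(z'',z')&=\Lag_t(u'',x')-\Lag_t(u',x'').
\end{align*}
\item Choose $\hat z_t\in Z$ such that $(\Phi+\phi_t(\hat z_t,\cdot)/\lambda,(\bz,\hat z_t))$ is safe. Query $\hat z_t$ and define the linear functional
\[
r_t(u',x')=\ip{x'}{H(\hat u_t-u)}-\ip{\hat x_t-x}{Hu'} .
\]
\item Choose $\theta_t\in[0,1]$ and $z^+\in Z$, and put $\tilde z=z+\theta_t(\hat z_t-z)$ and $\delta_t=\theta_tr_t(z^+-z)$. We require that the new state
\[
\Big(\Phi+\frac{\theta_t}{\lambda}\big[\phi_t(\hat z_t,\cdot)+r_t(\,\cdot-z^+)\big],\ (\bz,\tilde z,z^+)\Big)
\]
is safe, and that either $\theta_t=1$ and $\delta_t\le\nu$ (a \emph{full} step) or $\theta_t<1$ and $\delta_t=\nu$ (a \emph{damped} step).
\item After a damped step, append to the list whichever of the pairs $(p,q)=(\tilde u-u,\,x^+-\tilde x)$ and $(p,q)=(u^+-\tilde u,\,\tilde x-x)$ has the larger value of $|\ip{q}{Hp}|$.
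\end{enumerate}
\textbf{Return} $\bar z=\sum_t\theta_t\hat z_t\big/\sum_t\theta_t$.
}}
\end{center}

The method uses two queries per iteration. Indeed, $\Lag_t$ involves $G$ only through $Gu$, $G^*x$ and $\widehat G$. The functional $r_t$ is known after the query at $\hat z_t$, so the search in step 3 costs nothing. The vectors $Gp$ and $G^*q$ of a new pair follow by linearity from the queries at $z$, $\hat z_t$ and $z^+$. The last of these is made in the next iteration.

\begin{lemma}\label{lem:defined}
The choices in steps 2 and 3 are always possible.
\end{lemma}

\begin{proof}
Step 2 is Lemma \ref{lem:safe}$(ii)$. For step 3, let $\mathcal A\subseteq[0,1]\times Z$ be the set of $(\theta,z^+)$ for which the new state is safe. For fixed $\theta$, apply Lemma \ref{lem:safe}$(iii)$, and then Lemma \ref{lem:safe}$(ii)$ with $\phi(z^+,z')=\theta r_t(z'-z^+)/\lambda$. This shows that the fibre of $\mathcal A$ over $\theta$ is nonempty.

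Give $Z$ the weak topology. For each martingale, the left side of \eqref{safe} is lower semicontinuous in $(\theta,z^+)$ and convex in $z^+$. Thus $\mathcal A$ is compact and has nonempty convex fibres over $[0,1]$, so it is connected. The function $\theta r_t(z^+-z)$ is continuous on $\mathcal A$ and vanishes at $\theta=0$. If no full step exists, it exceeds $\nu$ on the whole fibre over $\theta=1$. It then takes the value $\nu$ at a point with $\theta<1$.
\end{proof}

\begin{theorem}\label{th:main}
Under Assumptions \ref{as:basic} and \ref{as:beta}, let $k\ge1$ and $\nu>0$. Algorithm \textbf{LRL}$(k,\nu)$ makes $4k$ queries, and the following hold.

\noindent$(i)$ If fewer than $k$ steps are damped, then $\gap(\bar z)\le6\nu$.

\noindent$(ii)$ Fewer than $k$ steps are damped whenever $\nu\ge81c_S\,\kappa_U\kappa_X\,e_k(G)/k$.

\noindent In particular, $4k$ queries suffice to reach a gap of at most $C\beta(E)\beta(F^*)R\,e_k(G)/k$.
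\end{theorem}

\begin{proof}
By the definition of $\Lag_t$, every $z'\in Z$ satisfies
\[
\Lag(\hat u_t,x')-\Lag(u',\hat x_t)=\phi_t(\hat z_t,z')+r_t(z'-z).
\]
Multiplied by $\theta_t$, the right side equals $\delta_t$ plus $\lambda$ times the increment of $\Phi(z')$ in iteration $t$. We sum over $t$ and use $\sum_t\delta_t\le2k\nu=\lambda$. Lemma \ref{lem:safe}$(i)$ for the final state gives
\[
\sum_t\theta_t\big[\Lag(\hat u_t,x')-\Lag(u',\hat x_t)\big]\le\lambda\Phi(z')+\lambda\le\lambda\big(3-\sigma(\bz)\big).
\]
Every $\theta_t$ is positive. Since $\Lag$ is convex in $u$ and affine in $x$, we obtain
\begin{equation}\label{key}
0\le\Big(\sum_t\theta_t\Big)\gap(\bar z)\le2k\nu\big(3-\sigma(\bz)\big).
\end{equation}
If fewer than $k$ steps are damped, then $\sum_t\theta_t\ge k$, which proves $(i)$.

For $(ii)$, note that \eqref{key} gives $\sigma(\bz)\le3$ however many steps are damped. Hence
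\begin{equation}\label{sqbound}
\Sq(\bu)\,\Sq(\bx)\le\tfrac94\kappa_U\kappa_X .
\end{equation}
The two terms of $r_t(\hat z_t-z)$ cancel, so $r_t(\tilde z-z)=0$. In a damped step we therefore have
\[
\nu=\theta_tr_t(z^+-\tilde z)=\ip{x^+-\tilde x}{H(\tilde u-u)}-\ip{\tilde x-x}{H(u^+-\tilde u)} .
\]
The appended pair thus satisfies $|\ip{q}{Hp}|\ge\nu/2=9\eta$.

Suppose that at least $k$ steps are damped, and consider the first $k$ pairs. Lemma \ref{lem:model} gives $\Pi_k\ge82^k$. On the other hand, $p_1,\dots,p_k$ are increments of $\bu$ at distinct times, and $q_1,\dots,q_k$ are increments of $\bx$ at distinct times. So \eqref{sqbound} gives $S_pS_q\le\frac94\kappa_U\kappa_X$. The condition on $\nu$ now implies the hypothesis of Lemma \ref{lem:entropy}, and hence $\Pi_k\le78^k$. This is a contradiction.
\end{proof}

\subsection{Adaptive low rank Lagrangian method}
The entropy numbers are usually unknown, but the number of damped steps is observed. Define
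\[
k(\epsilon)=\min\big\{k\ge1:\ 1944\,c_S\,\beta(E)\beta(F^*)R\,e_k(G)/k\le\epsilon\big\}.
\]

\begin{corollary}\label{cor:adapt}
Run \textbf{LRL}$(k,\epsilon/6)$ for $k=1,2,4,\dots$, and stop at the first run with fewer than $k$ damped steps. The output has gap at most $\epsilon$, and at most $16k(\epsilon)$ queries are made.
\end{corollary}

\begin{proof}
Since $e_k(G)/k$ is nonincreasing, Theorem \ref{th:main}$(ii)$ applies to every $k\ge k(\epsilon)$. The last run therefore has $k<2k(\epsilon)$. All runs together cost at most twice as much as the last one.
\end{proof}

\subsection{Explicit steps for symmetric norms}
A norm on $\R^n$ is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates.

\begin{theorem}\label{th:explicit}
Let $E=\R^n$ and $F=\R^m$ carry symmetric norms. Then steps 2 and 3 can be carried out by Bregman proximal steps with explicit quadratic and entropic divergences, together with a scalar search over $\theta_t$. Theorem \ref{th:main} holds for this method with $\kappa_U=CR\log^2(2n)$ and $\kappa_X=C\log^2(2m)$. If the norm of $E$ or of $F$ is Euclidean, one can take $\kappa_U=2R$ or $\kappa_X=2$, respectively.
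\end{theorem}

The proof is given in Appendix A.1.

\section{First order penalty methods}
We return to problem \eqref{problem} and take $X=\K^*\cap B_{F^*}$. The bound of Corollary \ref{cor:adapt} does not depend on $f$, so we may replace $f$ by $f/\rho$ for any penalty parameter $\rho>0$. Let $u_\rho$ be the primal output for accuracy $\epsilon'$, and let $d_\rho=\dist_\K(Gu_\rho+g)$. This distance is known without a further query. Taking a solution of \eqref{problem} as $u'$ in \eqref{saddle} gives
\begin{equation}\label{pen}
f(u_\rho)-f^*\le\rho\,(\epsilon'-d_\rho).
\end{equation}

Suppose first that an optimal multiplier $x^*$ exists and that $\rho\ge2\norm{x^*}$. Then $f(u_\rho)-f^*\ge-\rho d_\rho/2$. One call therefore gives $d_\rho\le2\epsilon'$ and $|f(u_\rho)-f^*|\le\rho\epsilon'$. Without a multiplier, we combine the outputs for two neighbouring penalty parameters.

\begin{theorem}\label{th:penalty}
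Under Assumptions \ref{as:basic} and \ref{as:beta}, let $\Delta=\sup_Uf-\inf_Uf$. An $\epsilon$-optimal solution of \eqref{problem} can be found with
\[
\Oh\big(k(\epsilon/6)\,\log\log(4+\Delta/\epsilon)\big)
\]
queries. No Lagrange multiplier needs to exist.
\end{theorem}

\begin{proof}
Put $\epsilon'=\epsilon/6$ and $\rho_j=6\cdot2^j$. Let $J\ge1$ be the least integer with $2^J\epsilon\ge\Delta$. Call an index $j$ \emph{good} if $d_{\rho_j}\le2\epsilon'$. By \eqref{pen}, $d_{\rho_J}\le\epsilon'+\Delta/\rho_J\le2\epsilon'$, so $J$ is good. If $0$ is good, then $u_{\rho_0}$ is $\epsilon$-optimal by \eqref{pen}.

Otherwise, bisection finds an index $j$ that is not good while $j+1$ is good. This takes $\Oh(1+\log J)$ calls. Write $\rho=\rho_j$. Since $d_\rho>2\epsilon'$, inequality \eqref{pen} gives
\[
f(u_\rho)-f^*\le-\rho d_\rho/2,\qquad f(u_{2\rho})-f^*\le2\rho\epsilon' .
\]
Let $s=\min\{1,4\epsilon'/d_\rho\}$ and $u=su_\rho+(1-s)u_{2\rho}$. By convexity, $f(u)\le f^*$ and $\dist_\K(Gu+g)\le4\epsilon'+2\epsilon'=\epsilon$.
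\end{proof}

\section{Lower complexity bounds}\label{sec:lower}
Both bounds concern the feasibility problem with $f=0$, $\K=\{0\}$ and $U$ a ball. They use a chain of the type introduced in \cite{Nem92}; see also \cite{KorSha,OuyXu}.

Consider a deterministic method with queries $(p_1,q_1),\dots,(p_k,q_k)$. Put $K=k+1$ and denote the output by $p_K$. Fix $v_1\in F$ and let $g=-v_1$. After query $t$, choose $a_t\in E^*$ that vanishes on $p_1,\dots,p_t$, and choose $v_{t+1}\in F$ that is annihilated by $q_1,\dots,q_t$. Finally choose $a_K$ that vanishes on $p_1,\dots,p_K$, put $v_{K+1}=0$, and define
\begin{equation}\label{chain}
Gu=\sum_{t=1}^K\ip{a_t}{u}\,(v_t-v_{t+1}).
\end{equation}
The answer to query $t$ involves only $a_1,\dots,a_t$ and $v_1,\dots,v_t$, so this construction is consistent. Suppose that $u^*\in E$ and $x^\circ\in F^*$ satisfy $\ip{a_t}{u^*}=\ip{x^\circ}{v_t}=1$ for all $t\le K$. Then $Gu^*+g=0$ and $\ip{x^\circ}{Gp_K+g}=-1$. Therefore
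\begin{equation}\label{residual}
\norm{Gp_K+g}\ge1/\norm{x^\circ}.
\end{equation}

\begin{theorem}\label{th:low1}
Let $E$ and $F$ be infinite dimensional UMD spaces. Let $\tau_1\ge\tau_2\ge\dots>0$ satisfy $\tau_j\le A\tau_{2j}$ for all $j$. Consider all feasible problems with $f=0$, $U\subseteq RB_E$ and $e_j(G)\le\tau_j$ for every $j\ge1$. For $k\ge4$, the smallest constraint violation that a deterministic method can guarantee with $k$ queries is
\[
\Theta\big(R\,\tau_k/k\big),
\]
where the constants depend only on $E$, $F$ and $A$.
\end{theorem}

\begin{proof}
The upper bound follows from Theorem \ref{th:main}, because $\tau_{\lfloor k/4\rfloor}\le A^3\tau_k$.

For the lower bound we use that UMD spaces are $K$-convex, so they contain uniformly complemented copies of $\ell_2^n$ \cite{FigTom,Pis}. That is, there is $\mu=\mu(E,F)$ with the following property. For every $n$ there are operators $I_E:\ell_2^n\to E$ and $P_E:E\to\ell_2^n$ with $P_EI_E=\mathrm{id}$, $\norm{I_E}\le1$ and $\norm{P_E}\le\mu$, and likewise for $F$.

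Take $n=2K$. In the chain, choose $a_t=P_E^*\alpha_t$ and $v_t=I_F\upsilon_t$, where $(\alpha_t)$ and $(\upsilon_t)$ are orthonormal systems. Each choice is subject to at most $2K-1$ linear conditions, so it is possible. Then $\norm{G}\le2\mu$. The points $u^*=I_E\sum_t\alpha_t$ and $x^\circ=P_F^*\sum_t\upsilon_t$ have norms at most $\sqrt K$ and $\mu\sqrt K$.

Now rescale, and use \eqref{residual}. For every $\tau>0$ we obtain a problem that is feasible in $RB_E$, has $\norm{G}\le\tau$ and $\operatorname{rank}G\le K$, and on which the violation is at least $R\tau/(2\mu^2K)$. A volume estimate gives $e_j(G)\le\tau\min\{1,3\cdot2^{-j/K}\}$. For $j\ge k$ we have $\tau_j\ge A^{-1}(j/k)^{-\log_2A}\tau_k$. Hence $e_j(G)\le\tau_j$ for all $j$ if $\tau$ is a sufficiently small multiple of $\tau_k$, the multiple depending only on $A$.
\end{proof}

The next result shows that neither constant $\beta$ can be removed from \eqref{main}, and that their product is the correct dependence.

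\begin{theorem}\label{th:low2}
Let $k\ge7$ and $1\le\beta_1,\beta_2\le k$. There are spaces $E,F$ of dimension $\Oh(k^4\log k)$, with $\beta(E)\le\beta_1$ and $\beta(F^*)\le\beta_2$, for which the following holds. For every $\tau>0$ and every deterministic method with $k$ queries, there is a feasible problem with $R=1$ and $e_{\lfloor k/4\rfloor}(G)\le\tau$ on which the constraint violation is at least $c\,\beta_1\beta_2\,\tau/k$.
\end{theorem}

The proof is given in Appendix A.2.

\section{Comparisons with previous work}
Any estimate $e_k(G)\le Mk^{-s}$ turns Corollary \ref{cor:adapt} into the query bound
\[
\Oh\Big(1+\big(\beta(E)\beta(F^*)RM/\epsilon\big)^{1/(1+s)}\Big).
\]

In Euclidean norms, the trivial estimate $e_k(G)\le\norm{G}$ recovers the order $1/\epsilon$ of \cite{NPG,Nes05,Nem04}. Without multipliers, level-set methods already reduce the order $\epsilon^{-3/2}$ of \cite{NPG} to $1/\epsilon$ up to a logarithm \cite{ABDFR}. Theorem \ref{th:penalty} improves on the order $1/\epsilon$ by a power of $\epsilon$ whenever the entropy numbers decay polynomially. Unlike \cite{NPG}, we do not bound the number of projections or of evaluations of $\nabla f$.

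For matrix games, Maurey's estimate \cite{Carl} gives
\[
e_k(G:\ell_1^n\to\ell_\infty^m)\le C\norm{G}\sqrt{\log(2n)\log(2m)/k}.
\]
The dual Sudakov inequality \cite{LedTal} gives $e_k(G:\ell_2^n\to F)\le C\,\Ex\norm{G\gamma}/\sqrt k$, and $\Ex\norm{G\gamma}\le C\norm{G}\sqrt{\log(2m)}$ when $F=\ell_\infty^m$. With Theorem \ref{th:explicit}, these two estimates yield both $\tilde\Oh(\epsilon^{-2/3})$ theorems of \cite{KOS26}. The exponent $2/3$ is thus the case $s=1/2$ of a general rule.

The bound also covers problems to which those theorems do not apply. Let $\Omega\subset\R^d$ be a smooth bounded domain, $E=L_p(\Omega)$ and $F=L_r(\Omega)$, with $1<p,r<\infty$. Suppose that $G$ maps $E$ boundedly into the Sobolev space $W^s_p(\Omega)$, where $s>d\max\{0,1/p-1/r\}$. Then $e_k(G)=\Oh(k^{-s/d})$ \cite{EdmTri}. For any $U$, $\K$ and $f$, the Lagrangian method needs $\Oh(\epsilon^{-d/(d+s)})$ queries. An example is optimal control of a second order elliptic equation with pointwise state constraints, where multipliers are often only measures. Theorem \ref{th:penalty} applies to it. Up to the factor $\log\log(1/\epsilon)$, it needs $\epsilon^{-1/2}$ state and adjoint solves for $d=2$ and $\epsilon^{-3/5}$ for $d=3$.

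Several ingredients of the method have precedents. Steps 2 and 3 form an extragradient step, as in \cite{Nem04}. Improving a model of the operator after a failed step is the strategy of \cite{KOS25,KOS26} and of the quasi-Newton methods in \cite{JiaMok}. Damping in place of a line search appears in \cite{CHJJS}. Comparing determinants with entropy numbers was used for greedy approximation in \cite{LiSie}. Regularizers that avoid strong convexity on $\ell_\infty$ balls were introduced in \cite{She}, and control of the movement of iterates in non-Euclidean norms is central to \cite{MarGuz}. What is new here is the link between these tools: the damped steps bound $\Sq$, and this bound together with $e_k(G)$ limits the determinant of the model.

\section{Appendix}
\noindent\textbf{Appendix A.1}

\begin{proof}[Proof of Theorem \ref{th:explicit}]
\emph{Reduction to one inequality.} Suppose that before move $j$ of a path we choose a Bregman divergence $V_j$ of a smooth strongly convex function. We require that $V_j$ is a sum of a primal and a dual part, is convex in its second argument, and depends continuously on $z_0,\dots,z_{j-1}$. Put
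\[
\mathcal D_j(z',z^+)=V_j(z',z_{j-1})-V_j(z',z^+)-V_j(z^+,z_{j-1}),
\]
and suppose that all paths and all $z'$ satisfy
\begin{equation}\label{div}
\sum_j\mathcal D_j(z',z_j)\le2-\sigma(\bz).
\end{equation}
Now call a state safe if $\Phi\le\sum_j\mathcal D_j(\cdot,z_j)$. Then Lemma \ref{lem:safe}$(i)$ is \eqref{div}. Part $(iii)$ holds because $\mathcal D_j(z',\cdot)$ is concave and vanishes at $z_{j-1}$.

In step 2, let $\hat z_t$ be the saddle point of $\Lag_t/\lambda$ regularized by $V_j(\cdot,z)$. In step 3, let $z^+$ minimize $V_{j+1}(\cdot,\tilde z)-\theta_tr_t/\lambda$. The optimality conditions and the three point identity show that both states are safe. The point $z^+$ depends continuously on $\theta_t$, so a full or a damped step exists. The proof of Theorem \ref{th:main} then applies unchanged. We may also run the method on a compact convex set that is mapped linearly onto $Z$, with $\sigma$ evaluated on the image of the path.

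It remains to construct $V_j$. We treat $U$ and show that its part of the sum in \eqref{div} is at most $1-\Sq(\bu)/\kappa_U$. The set $X$ is treated in the same way, since the dual norm is symmetric. In the Euclidean case, $V_j(u',u)=|u'-u|^2/(8R^2)$ gives the bound $\frac12-\Sq(\bu)^2/(8R^2)\le1-\Sq(\bu)/(2R)$.

In the general case put $\Lambda=\log(2n)$. Write $\Sq_\infty$ and $\Sq_1$ for $\Sq$ in the norms of $\ell_\infty^n$ and $\ell_1^n$. Below, $y_0,\dots,y_N$ is a path, $y$ is the comparison point, and vector operations act on coordinates.

\emph{A divergence for the box $[0,1]^n$.} Let $V_j(y,y')=\frac12\sum_iw_{j,i}(y_i-y_i')^2$, where
\[
w_{1,i}=1/n,\qquad w_{j+1}=w_j\big(1+\tfrac12(y_j-y_{j-1})^2\big).
\]
Then $V_j(y_j,y_{j-1})=\norm{w_{j+1}-w_j}_1$ and $V_{j+1}(y,y_j)-V_j(y,y_j)\le\frac12\norm{w_{j+1}-w_j}_1$. Summing, with $w=w_{N+1}$, gives $\sum_j\mathcal D_j\le1-\frac12\norm{w}_1$. The update also gives $\sum_j(y_{j,i}-y_{j-1,i})^2\le4\log(n\norm{w}_1)$ for each $i$. The standard bound on the maximum of $n$ Gaussians and $\norm{w}_1\ge1$ yield $\Sq_\infty\le C\Lambda\norm{w}_1$. Thus
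\begin{equation}\label{box}
\sum_j\mathcal D_j\le1-\Sq_\infty/(C\Lambda).
\end{equation}

\emph{A divergence for $\{y\ge0:\norm{y}_1\le1\}$.} Let
\[
V_j(y,y')=\sum_i\Big[(y_i+v_{j,i})\log\frac{y_i+v_{j,i}}{y_i'+v_{j,i}}-y_i+y_i'\Big],
\]
where $v_1=\max\{1/n,\,y_0/4\}$ and $v_{j+1}=\max\{v_j,\,y_j/4\}$. Then $V_1(y,y_0)\le C\Lambda$. The derivative of the $i$-th term with respect to the shift $v_i$ is $\log s+1-s\le0$, where $s=(y_i+v_i)/(y_i'+v_i)$. While the shift is being raised we have $y_i'=y_{j,i}\ge4v_i$. If also $v_i\ge y_i$, then $s\le2/5$ and the derivative is at most $-1/4$. With $v=v_{N+1}$, it follows that
\[
\sum_j\big[V_{j+1}(y,y_j)-V_j(y,y_j)\big]\le-\tfrac14\big(\norm{v}_1-\norm{v_1}_1-\norm{y}_1\big)\le1-\tfrac14\norm{v}_1 .
\]
Let $Q=\sum_jV_j(y_j,y_{j-1})$. Since $y_j+v_{j'}\le5v$ for all $j,j'$, we have $Q\ge\sum_{i,j}(y_{j,i}-y_{j-1,i})^2/(10v_i)$. The Minkowski and Cauchy--Schwarz inequalities give $\Sq_1\le(10\norm{v}_1Q)^{1/2}\le C(\norm{v}_1+Q)$. Thus
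\begin{equation}\label{simplex}
\sum_j\mathcal D_j\le C\Lambda-\tfrac14\norm{v}_1-Q\le C\Lambda-\Sq_1/C .
\end{equation}

\emph{Combination.} Let $\varphi(r)$ be the norm of a vector with $r$ ones and $n-r$ zeros. If $\norm{u}\le R$, then the $i$-th largest modulus of a coordinate of $u$ is at most $R/\varphi(i)$. Group the coordinates by sign and by rank $2^l\le i<2^{l+1}$. This gives
\[
u=R\sum_{0\le l\le\log_2n}\frac{y^{l,+}-y^{l,-}}{\varphi(2^l)},\qquad
y^{l,\pm}\in[0,1]^n,\quad\norm{y^{l,\pm}}_1\le2^l .
\]
We run the method on the set of all such tuples whose image lies in $U$. The extreme points of $B_{\ell_\infty}\cap rB_{\ell_1}$ have norm $\varphi(r)$, so $\norm{h}\le\varphi(r)\max\{\norm{h}_\infty,\norm{h}_1/r\}$ for every $h$. Hence
\[
\Sq(\bu)\le R\sum_{l,\pm}\big[\Sq_\infty(\mathbf y^{l,\pm})+\Sq_1(2^{-l}\mathbf y^{l,\pm})\big].
\]
Apply the first divergence to each $y^{l,\pm}$, and $\Lambda^{-1}$ times the second to each $2^{-l}y^{l,\pm}$. Add these $\Oh(\Lambda)$ terms and divide by $C\Lambda$. By \eqref{box} and \eqref{simplex}, the resulting sum is at most $1-\Sq(\bu)/(CR\Lambda^2)$.
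\end{proof}

\noindent\textbf{Appendix A.2}

\begin{proof}[Proof of Theorem \ref{th:low2}]
\emph{The spaces.} Let $K=k+1$ and $N=\lceil CK^3\log K\rceil$, and split $\R^{NK}$ into $K$ blocks of size $N$. To each string $\omega\in\{1,\dots,N\}^t$ with $1\le t\le K$ we assign a unit vector $h_\omega$ in block $t$. We require two properties:
\begin{itemize}
\item the $N$ extensions of any string by one symbol give an orthonormal basis of their block;
\item $|\ip{h_\omega}{h_{\omega'}}|\le1/K$ whenever $\omega\ne\omega'$.
\end{itemize}
Independent random orthonormal bases have these properties with positive probability. Indeed, there are at most $KN^{2K}$ pairs within blocks, and each fails with probability at most $2e^{-N/(2K^2)}$.

For a string $\omega$ of length $K$, let $s_\omega$ be the sum of the vectors assigned to its $K$ nonempty prefixes. Let $T$ be the convex hull of all $\pm s_\omega$ and of the Euclidean unit balls of the blocks. Its gauge satisfies $\norm{u}_T\le\sqrt K|u|$. Equip $E$ and $F^*$ with the norms
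\[
\max\big\{(\beta_i/K)\norm{\cdot}_T,\ |\cdot|/\sqrt K\big\},
\]
with $i=1$ for $E$ and $i=2$ for $F^*$. Such a norm lies between $|\cdot|/\sqrt K$ and $\beta_i|\cdot|/\sqrt K$. Hence $\beta(E)\le\beta_1$ and $\beta(F^*)\le\beta_2$. Each $s_\omega$ has norm $1$ in both spaces.

\emph{The chain.} We build a string $\omega$ one symbol at a time. At stage $t$, let $P$ be the orthogonal projection onto the span of the $t$-th blocks of $p_1,\dots,p_t$. Some extension of the current string has a vector $h$ with $|Ph|^2\le K/N\le K^{-2}$. Select it and put
\[
a_t=\frac{h-Ph}{1-|Ph|^2}.
\]
Then $a_t$ vanishes on $p_1,\dots,p_t$, and $\ip{a_t}{h}=1$ and $|a_t|\le2$. Moreover, $|\ip{a_t}{h'}|\le3/K$ for the vector $h'$ of any other string. Construct the vectors $v_t$ in the same way from $q_1,\dots,q_{t-1}$, along a second string $\omega'$. With $u^*=s_\omega$ and $x^\circ=s_{\omega'}$, the problem is feasible in $B_E$, and \eqref{residual} shows that the violation is at least $1$.

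\emph{The entropy numbers.} For $u\in T$, consider the sequence $\xi_t=\ip{a_t}{u}$, extended by zero at both ends. Its total variation is at most $8$. It suffices to check this on the generators of $T$. For a vector $s_{\omega''}$, the sequence equals $1$ on the common prefix with $\omega$ and has modulus at most $3/K$ afterwards. For a unit vector of a block, it has a single nonzero entry of modulus at most $2$. The same bound holds for the sequence $\ip{x}{v_t}$ with $x\in T$. By \eqref{chain}, a uniform change of $\delta$ in $\xi$ therefore changes $\ip{x}{Gu}$ by at most $8\delta$ for all $x\in T$.

Let $b=\lfloor c_1K\rfloor$ and $\delta=9/(b+1)$, where $c_1$ is a small absolute constant. Interpolate $\xi$ linearly. Follow it by a step function that starts at $0$ and jumps by $\pm\delta$ whenever the distance to $\xi$ reaches $\delta$. Each jump uses up variation $\delta$, so there are at most $b$ jumps. At integer times, the number of such step functions is at most $\binom{2K+b}{b}$, which is at most $2^{K/8}\le2^{\lfloor k/4\rfloor}$ if $c_1$ is small enough. Since $B_E\subseteq(K/\beta_1)T$ and $B_{F^*}\subseteq(K/\beta_2)T$, we conclude that
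\[
e_{\lfloor k/4\rfloor}(G)\le\frac{8\delta K^2}{\beta_1\beta_2}\le\frac{CK}{\beta_1\beta_2}.
\]
Multiplying $G$ and $g$ by $\tau\beta_1\beta_2/(CK)$ proves the theorem.
\end{proof}

\end{document}
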